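\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Risk}{\mathcal R_n}
\newcommand{\Mm}{\mathfrak M_n}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Local Minimax Optimality of the Gaussian NPMLE\\ at Every Mixing Law}
\author{Claude}
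\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the unconstrained nonparametric maximum likelihood estimator
of a Gaussian location mixture is locally minimax under squared Hellinger
loss, with no assumption on the mixing law. For every dimension $d$, sample
size $n$ and mixing law $G$, its risk at $G$ is at most $C_d$ times the
minimax risk over the laws obtained by moving the mass of $G$ a distance at
most one. The estimator is therefore minimax up to a constant over classes
defined by an arbitrary tail bound, and the constant does not depend on the
tail. The exact rate is $(\log n/\log\log n)^d/n$ for compact support,
$(\log n)^{d/2+d/\alpha}/n$ for sub-Weibull tails of order $\alpha\leq2$,
and $n^{-p/(p+d)}$, with no logarithm, under a bounded $p$th moment. The case
$\alpha=2$ is a recent theorem of Wang and Li.

The upper and lower bounds are both expressed through the sizes of certain
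interpolation sets. The main step shows that these sizes control the
approximate linear dimension of a local Hellinger ball. Its proof combines
positivity of mixing measures with a determinant estimate for exponential
sums. A convexity argument then converts dimension into risk without
bracketing entropy.
\end{abstract}

\noindent\emph{MSC:} primary 62G07; secondary 62C20.\\
\emph{Keywords:} Gaussian location mixtures, nonparametric maximum
likelihood, local minimax risk, adaptation, Hellinger distance.

\section{Introduction}\label{sec:intro}

Denote the standard normal density on $\R^d$ by $\phi$, the Euclidean norm by
$|\cdot|$, and the Borel probability laws on a set $S$ by $\mathcal P(S)$.
The data $X_1,\ldots,X_n$ are an i.i.d.\ sample from
\[
 f_G(x)=\int\phi(x-\theta)\,dG(\theta),\qquad G\in\mathcal P(\R^d),
\]
and the loss is $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. By a nonparametric
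maximum likelihood estimator (NPMLE) we mean a measurable selection
\begin{equation}\label{eq:mle}
 \widehat G_n\in\operatorname*{arg\,max}_{G'\in\mathcal P(\R^d)}
 \sum_{i=1}^n\log f_{G'}(X_i).
\end{equation}
Such selections exist \citep[Lemma~4.2]{WL2026}, and all results below hold
for each of them. The risk of the NPMLE and the minimax risk of a class
$\mathcal G$ are
\[
 \Risk(G)=\E_GH^2(f_{\widehat G_n},f_G),\qquad
 \Mm(\mathcal G)=\inf_{\widetilde f}\sup_{G\in\mathcal G}
 \E_GH^2(\widetilde f,f_G),
\]
where $\widetilde f$ ranges over all density estimators.

\citet[Theorem~1.1 and Corollary~1.2]{WL2026} prove that the NPMLE attains
the minimax rate $(\log n)^d/n$ when the mixing law is sub-Gaussian with a
fixed parameter. The univariate case is due to
\citet[Theorem~1.1(i)]{HM2026}. Since \eqref{eq:mle} makes no reference to
tails, one would like to know whether its optimality depends on them at all.
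We show that it does not.

Write $W_\infty(G,G')\leq b$ if $G$ and $G'$ have a coupling with
$|\theta-\theta'|\leq b$ almost surely, and let
$\U_b(G)=\{G':W_\infty(G,G')\leq b\}$.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $0<b\leq B<\infty$. There is a constant $C_{d,b,B}$ such
that, for every $n\geq1$ and every $G\in\mathcal P(\R^d)$,
\[
 \sup_{G_0\in\U_B(G)}\Risk(G_0)\leq C_{d,b,B}\,\Mm(\U_b(G)).
\]
\end{theorem}

Thus knowing the mixing law in advance, up to a displacement of its mass by
$b$, improves on the NPMLE by at most a constant factor. Call a class
$\mathcal G$ \emph{$(b,B)$-thick} if each of its members lies in some
$\U_B(G)$ with $\U_b(G)\subseteq\mathcal G$. Some condition of this kind is
needed in the next statement, since a class with one element has minimax
risk zero.

\begin{corollary}\label{cor:thick}
Every nonempty $(b,B)$-thick class satisfies
\[
 \Mm(\mathcal G)\leq\sup_{G\in\mathcal G}\Risk(G)
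 \leq C_{d,b,B}\,\Mm(\mathcal G),\qquad n\geq1.
\]
This applies with $B=b$ to
\[
 \bigl\{G:G\{|\theta|>u\}\leq\tau(u)\text{ for all }u\geq b\bigr\}
 \quad\text{and}\quad
 \Bigl\{G:\int\psi(\max\{|\theta|,b\})\,dG\leq1\Bigr\},
\]
for any function $\tau\geq0$ and any nondecreasing $\psi\geq0$ with
$\psi(b)\leq1$. The constant does not depend on $\tau$ or $\psi$.
\end{corollary}

The proof also gives an explicit bound at each mixing law. Put
$\log_+u=\max\{0,\log u\}$ and $\Phi(u)=\min\{1,u\}+(\log_+u)^{d/2}$.

\begin{theorem}\label{thm:explicit}
For every $d\geq1$, $n\geq1$ and $G\in\mathcal P(\R^d)$,
\[
 \Risk(G)\leq\frac{C_d}{n}\int_{\R^d}\Phi(nf_G(x))\,dx.
\]
\end{theorem}

This contains the main theorem of \citet{WL2026}: bound the integrand by
$C(\log n)^{d/2}$ within distance $C\sqrt{\log n}$ of the mean, and by
$Cnf_G$ elsewhere. For other standard classes we obtain the following exact
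orders.

\begin{corollary}\label{cor:rates}
For each class $\mathcal G$ below, both $\sup_{G\in\mathcal G}\Risk(G)$ and
$\Mm(\mathcal G)$ are of the stated order.
\begin{enumerate}
\item[(i)] For $\mathcal G=\mathcal P([-R,R]^d)$ the order is
\[
 \min\Bigl\{1,\ \frac1n\Bigl(\frac{L}{\log(1+\sqrt L/R)}\Bigr)^d\Bigr\},
 \qquad L=\log(e+n/R^d),
\]
uniformly in $R\geq1$ and $n\geq1$. For fixed $R$ this is
$(\log n/\log\log n)^d/n$.
\item[(ii)] For
$\mathcal G=\{G:G\{|\theta|>u\}\leq2e^{-(u/\sigma)^\alpha}\text{ for all }u>0\}$
the order is $(\log n)^{d/2+d/\alpha}/n$ if $0<\alpha\leq2$, and
$(\log n/\log\log n)^d/n$ if $\alpha>2$.
\item[(iii)] For $\mathcal G=\{G:\int|\theta|^p\,dG\leq\sigma^p\}$ the order
is $n^{-p/(p+d)}$.
\end{enumerate}
In (ii) and (iii), $\alpha,p,\sigma>0$ are fixed and $n\to\infty$.
\end{corollary}

\subsection{Proof strategy and relation to earlier results}

We cover the region where the data are dense by balls, called blocks. A
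block has radius about $r$ when the largest expected counts near it are
about $e^{r^2}$. In each block we count how many locations can carry atoms
whose masses are separately detectable. Adding these counts, and a term for
the sparse region, gives a number $\D$. We prove that both sides of
Theorem~\ref{thm:main} are of order $\D/n$. The lower bound, in
Appendix~\ref{sec:lower}, follows Assouad's method.

For the upper bound we start from the likelihood inequality for convex
classes of \citet{vdG1996}. Section~\ref{sec:convex} shows that a linear space
of dimension $N$ contributes $O(N)$ to the resulting process. The argument
shrinks a convex body toward a maximizer and compares volumes, a device used
for universal portfolios by \citet{BK1999}. For bounded exp-concave losses, a
rate $N/n$ without logarithms was obtained by \citet{PZ2023}.

It remains to bound the approximate dimension of a local Hellinger ball,
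which is done in Section~\ref{sec:local}. The difficulty is that a competing
mixing measure may put mass where the true one has none. We first control its
integrals against fourth powers of exponential sums, using their positivity.
We then show that these fourth powers and their shifts stably span a space of
small codimension. This step rests on the multiplicativity of leading
coefficients, as in the work of \citet{Zakh1975} and \citet{WN2014} on
Chebyshev constants.

The general risk bounds of \citet{Zhang2009} and \citet{SG2020} match the
lower bounds of \citet{KG2022} up to powers of $\log n$. Under a moment
condition, those upper bounds exceed $n^{-p/(p+d)}$ by such a power, and the
lower bound is $n^{-p/(p+d)}(\log n)^{-3d/2}$.
Corollary~\ref{cor:rates}(iii) improves both. For a fixed compact support,
\citet{WL2026} give $(\log n)^d/n$, and \citet{Jiang2026} gives
$(\log n)^{d+1}/\{n(\log\log n)^d\}$ for the constrained NPMLE.
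Corollary~\ref{cor:rates}(i) improves the first of these by
$(\log\log n)^d$ and requires no knowledge of the support.

When $d=1$, the minimax rate for a fixed interval is due to
\citet[Theorem~20]{PW2021} and \citet[Theorem~18]{CW2026}. Individual
univariate cases of Corollary~\ref{cor:rates} thus overlap with these papers
and with \citet{HM2026}, and we claim no priority for those cases. For the
NPMLE constrained to a cube, \citet{HSW2026} show that
$(\log n/\log\log n)^d$ also bounds the order of the number of atoms.
\citet{ZV2026} prove a parametric rate for the constrained NPMLE at a fixed
finite mixture. Our results do not imply theirs, because our benchmark is a
neighborhood of fixed radius.

\section{Likelihood bounds via convexity}\label{sec:convex}

Let $G_0$ be the true mixing law and put $F_0=nf_{G_0}$. We use the Huber
function
\[
 \chi(y)=y^2/8\quad(|y|\leq4),\qquad \chi(y)=|y|-2\quad(|y|>4).
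\]
It is even, convex and $1$-Lipschitz, and $\chi(2y)\leq4\chi(y)$. For a Borel
set $A$, let $n_A=\#\{i:X_i\in A\}$ and $\mu_A=\int_AF_0$. For a function $y$
with $\int_A|y|F_0<\infty$, define
\[
 \Psi_A(y)=\int_A\chi(y)F_0,\qquad
 S_A(y)=\sum_{i:X_i\in A}\{y(X_i)-\chi(y(X_i))\}-\int_AyF_0.
\]
Both are additive in $A$, and $S_A$ is concave in $y$. If $u=(y+g)/2$, then
\begin{equation}\label{eq:mid}
 S_A(y)\leq2S_A(u)-S_A(g),\qquad \Psi_A(y)\leq8\Psi_A(u)+2\Psi_A(g).
\end{equation}
For $y\geq-1$ we have $|y-\chi(y)|\leq2$ and $(y-\chi(y))^2\leq11\chi(y)$.
Since $e^v\leq1+v+v^2$ for $|v|\leq1$, functions $y\geq-1$ satisfy
\begin{align}
 S_A(y)+\Psi_A(y)&\leq2n_A+2\mu_A,\label{eq:trivial}\\
 \E e^{\lambda S_A(y)}&\leq\exp\{(-\lambda+11\lambda^2)\Psi_A(y)\},
 \qquad|\lambda|\leq1/2.\label{eq:mgf}
\end{align}

\begin{lemma}[A linear space]\label{lem:linear}
Let $\mathcal V$ be an $N$-dimensional space of bounded Borel functions on
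$A$, and let $Y_0$ be the supremum of $S_A+\Psi_A/8$ over
$\mathcal C=\{y\in\mathcal V:y\geq-1\}$. Then $\E e^{Y_0/200}\leq2^{3N/2}$.
\end{lemma}

\begin{proof}
Drop the subscript $A$ and put $\lambda=1/100$. By monotone convergence we
may intersect $\mathcal C$ with a large ball, so that it is a compact convex
neighborhood of $0$ in $\mathcal V$. All integrals below are over
$\mathcal C$, with respect to Lebesgue measure. Let $I(a)=\int e^{-a\Psi}$.
The inequality $\Psi(y/2)\leq\Psi(y)/2$ gives $I(\lambda/2)\leq2^NI(\lambda)$.
Put
\[
 I_0=\int e^{\lambda(S-\Psi/4)},\qquad
 I_1=\int e^{\lambda(2S+\Psi)},\qquad
 I_2=\int e^{\lambda(-S-7\Psi/4)}.
\]
By \eqref{eq:mid}, for $y,g\in\mathcal C$,
\[
 (S+\Psi/8)(y)+(S-\Psi/4)(g)\leq(2S+\Psi)\bigl((y+g)/2\bigr).
\]
Multiply by $\lambda$, exponentiate, integrate in $g$ and take the supremum
in $y$. This gives $e^{\lambda Y_0}I_0\leq2^NI_1$. By Cauchy--Schwarz,
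$I(\lambda)^2\leq I_0I_2$. By \eqref{eq:mgf}, $\E I_1$ and $\E I_2$ are at
most $I(\lambda/2)$. Hence
\[
 \E e^{\lambda Y_0/2}\leq2^{N/2}\,\frac{\E\sqrt{I_1I_2}}{I(\lambda)}
 \leq2^{3N/2}.\qedhere
\]
\end{proof}

Say that a class $\mathcal Y$ of Borel functions $y\geq-1$ on $A$ is
\emph{$(N,M)$-approximable} if the following holds. There are a space
$\mathcal V$ of bounded Borel functions with $\dim\mathcal V\leq N$, and
functions $g_1,\ldots,g_M$ with $|g_j|\leq1/2$ and $\int_Ag_j^2F_0\leq1$, such
that each $y\in\mathcal Y$ can be written as
\[
 y=y_1+y_2+y_3,\qquad y_1\in\mathcal V,\quad
 y_2\in\operatorname{conv}\{\pm g_j\},\quad |y_3|\leq\frac1{2+2\mu_A}.
\]

\begin{lemma}[An approximately linear class]\label{lem:approx}
If $\mathcal Y$ is $(N,M)$-approximable, there is a random variable $Y\geq0$
with $S_A+\Psi_A/32\leq Y$ on $\mathcal Y$ and
$(\E Y^2)^{1/2}\leq C\{N+\log(2M)\}$. The constant is absolute.
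\end{lemma}

\begin{proof}
We have $y_1/2\geq-1$ and $\Psi_A(y_2)\leq1/8$. Apply \eqref{eq:mid} to
$y_1+y_2$ with $g=-y_2$. Use the convexity of $-S_A$ for the term in $y_2$,
and the Lipschitz property of $\chi$ to restore $y_3$. The result is
\[
 S_A(y)+\frac{\Psi_A(y)}{32}\leq
 2Y_0+\max_{j,\pm}\{-S_A(\pm g_j)\}_++1+\frac{n_A+\mu_A}{1+\mu_A}.
\]
The first term is nonnegative and has $L^2$ norm $O(N+1)$ by
Lemma~\ref{lem:linear}. The second has $L^2$ norm $O(\log(2M))$, because
\eqref{eq:mgf} gives $\E e^{-S_A(\pm g_j)/2}\leq2$. The last is bounded in
$L^2$.
\end{proof}

\section{Local scales and resolved sets}\label{sec:blocks}

Fix $G$, $n$, $b$ and $B$. We may assume $b\leq1\leq B$. Constants $c,C>0$
depend only on $d,b,B$. Write $\B(z,u)$ for the closed ball with center $z$
and radius $u$, and $\B_u=\B(0,u)$.

Partition $\R^d$ into a grid of half-open cubes of side $b/\sqrt d$, called
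\emph{cells}. A cell $Q$ has center $c_Q$ and mass $m_Q=nG(Q)$. Put
$m(\theta)=m_Q$ for $\theta\in Q$. Any law that gives each cell the same
probability as $G$ belongs to $\U_b(G)$. With $\eta=10^{-3}$, define
\begin{align*}
 \rho(x)&=\max\Bigl\{0,\ \max_{Q:\,m_Q\geq1}
   \bigl(\sqrt{\log m_Q}-\eta|x-c_Q|\bigr)\Bigr\},\\
 w(x)^2&=\max\Bigl\{1,\ \max_Qm_Qe^{-|x-c_Q|^2/2}\Bigr\}.
\end{align*}
The function $\rho$ is $\eta$-Lipschitz and has compact support. For all $x$
and $Q$,
\begin{equation}\label{eq:mass}
 \log m_Q\leq(\rho(x)+\eta|x-c_Q|)^2\leq1.01\rho(x)^2+\eta|x-c_Q|^2.
\end{equation}
If $G'\in\U_B(G)$, a coupling with $G$ gives
\begin{equation}\label{eq:coupling}
 nf_{G'}(x)=\sum_Qm_Q\exp\{-|x-c_Q|^2/2+O(1+|x-c_Q|)\}.
\end{equation}
In particular,
\begin{equation}\label{eq:envelope}
 nf_{G'}(x)\leq C\sum_Qm_Qe^{-|x-c_Q|^2/4}\leq Ce^{1.01\rho(x)^2}.
\end{equation}

Let $\Omega=\{\rho\geq r_0\}$, where $r_0=r_0(d,b,B)$ is large. When a point
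$z\in\Omega$ is under discussion, we write
\[
 r=\rho(z),\qquad t=r^{6/5}.
\]
The constants in estimates at a single $z$ do not depend on $r_0$, and we take
$r_0$ large enough for all these estimates. Thus $e^{Cr}$ absorbs powers of
$r$, and $e^{ct}$ absorbs $e^{Cr}$. Once $r_0$ is fixed, \eqref{eq:mass} gives
\begin{equation}\label{eq:light}
 m_Q\leq C\min\{1,m_Q\}\,e^{\eta|x-c_Q|^2},\qquad x\notin\Omega.
\end{equation}

\begin{lemma}[The weight]\label{lem:weight}
Let $z\in\Omega$ and $G'\in\U_B(G)$. On $\B(z,4r)$ the function $\log w$ is
$r$-Lipschitz, and
\[
 1\leq w\leq e^{0.51r^2},\qquad e^{-Cr}w^2\leq1+nf_{G'}\leq e^{Cr}w^2.
\]
On $\B(z,21r)$ we have $m\leq e^{2r^2}$.
\end{lemma}

\begin{proof}
On $\B(z,4r)$ we have $1.01\rho^2\leq1.02r^2$, so \eqref{eq:mass} bounds $w$.
It also gives $m_Qe^{-|x-c_Q|^2/2}\leq e^{-|x-c_Q|^2/5}$ when
$|x-c_Q|\geq2r$. Such cells do not attain the maximum defining $w$, and they
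contribute $O(1)$ to \eqref{eq:coupling}. The remaining $O(r^d)$ cells give
the Lipschitz bound and the comparison with $nf_{G'}$. The last claim follows
from $\log m_Q\leq\rho(c_Q)^2$.
\end{proof}

\subsection{Resolved sets}

Put $K(x,\theta)=\phi(x-\theta)/w(x)$. A \emph{test function} at $z\in\Omega$
is a finite sum
\[
 u(\theta)=\sum_xa_xK(x,\theta),\qquad x\in\B(z,2r),\quad\sum_x|a_x|\leq1.
\]
A finite set $\Theta\subset\B(z,21r)$ is \emph{resolved} at $z$ if for each
$\theta\in\Theta$ some test function $u$ vanishes on
$\Theta\setminus\{\theta\}$ and satisfies $m(\theta)|u(\theta)|\geq e^t$. Let
$N(z)$ be the largest size of a resolved set.

\begin{lemma}[Integrals of test functions]\label{lem:test}
Let $\omega(\theta)=\int_{|h|\leq1}e^{h\cdot(\theta-z)}\,dh$. Then
$\omega\geq c$ everywhere, and $\omega\leq e^{Cr}$ on $\B(z,21r)$. For each
test function $u$ at $z$ and each finite signed measure $\beta$,
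\[
 \Bigl|\int u\,\omega\,d\beta\Bigr|
 \leq e^{Cr}\int_{\B(z,3r)}\frac{|\phi*\beta|}{w}.
\]
\end{lemma}

\begin{proof}
Take $z=0$. The lower bound on $\omega$ is Jensen's inequality, and the upper
bound is immediate. Integrate the identity
$\phi(x-\theta)e^{h\cdot\theta}=e^{h\cdot x+|h|^2/2}\phi(x+h-\theta)$ in $h$
and $\theta$, and use $w(x+h)\leq e^rw(x)$.
\end{proof}

\begin{lemma}[Size of resolved sets]\label{lem:size}
Let $z\in\Omega$.
\begin{enumerate}
\item[(a)] We have $N(z)\leq Cr^{2d}$. If all cells with $m_Q\geq1$ lie in a
ball of radius $R\geq1$, then $N(z)\leq C\{r^2/\log(2+r/R)\}^d$.
\item[(b)] If $R\geq b/(4\sqrt d)$ and $m\geq e^{0.8r^2}$ on $z+[-R,R]^d$,
then $N(z)\geq c\{r^2/\log(2+r/R)\}^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Test functions are bounded by one, so $m\geq1$ on a resolved set
$\Theta$. It therefore suffices to prove the second bound when $\Theta$ lies
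in a ball of radius $R\in[1,21r]$. By Fourier inversion, the directional
derivatives of $\phi$ of order $k$ are at most $k^{k/2}$ in modulus. On this
ball, every test function is thus within $(eR/\sqrt k)^k$ of a polynomial of
degree less than $k$. Take $k=\lceil C_1r^2/\log(2+r/R)\rceil$ with $C_1$
large. Then $\sqrt k/(eR)\geq(2+r/R)^{1/2}$, so the error is at most
$e^{-2r^2}$.

Let $u_i$ be the test function attached to $\theta_i\in\Theta$. The matrix
$(m(\theta_j)u_i(\theta_j))$ is diagonal, with diagonal entries of modulus at
least $e^t$. It is entrywise within $1$ of a matrix of rank at most $k^d$. If
$|\Theta|>k^d$, a principal submatrix of the latter of order $k^d+1<e^t$
would be strictly diagonally dominant, hence invertible. So $|\Theta|\leq k^d$.

(b) Take $z=0$. Decreasing $R$ if necessary, which changes the claim by a
constant factor, assume $R\leq r/(10\sqrt d)$. Let
$k=\lfloor c_1r^2/\log(2+r/R)\rfloor$ with $c_1$ small, put $q_j=jR/k$, and
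let $\Theta=\{q_0,\ldots,q_k\}^d$. For $q=(q_{i_1},\ldots,q_{i_d})$ consider
\[
 g(\theta)=\phi(\theta)\prod_{l=1}^d\prod_{j\neq i_l}
 \bigl(e^{\theta_l/r}-e^{q_j/r}\bigr).
\]
It vanishes on $\Theta\setminus\{q\}$. It is a combination of the functions
$\phi(\theta)e^{x\cdot\theta}=e^{|x|^2/2}w(x)K(x,\theta)$ with
$|x|\leq\sqrt d\,k/r\leq r/10$, and the absolute values of the coefficients
sum to at most $3^{dk}$. Hence $u=3^{-dk}e^{-0.52r^2}g$ is a test function.
Since $i!(k-i)!\geq(k/2e)^k$ and $\phi(q)\geq e^{-0.01r^2}$,
\[
 m(q)|u(q)|\geq e^{0.27r^2}\Bigl(\frac{R}{6er}\Bigr)^{dk}
 \geq e^{0.2r^2}\geq e^t
\]
if $c_1$ is small enough. So $\Theta$ is resolved.
\end{proof}

\subsection{The effective dimension}

Call $Z\subset\Omega$ \emph{separated} if the balls $\B(z,\rho(z)/4)$,
$z\in Z$, are disjoint. Such sets have bounded cardinality because $\Omega$
is bounded. If $Z$ is maximal, the Lipschitz property of $\rho$ shows that
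the balls $\B(z,\rho(z))$ cover $\Omega$. On $\B(z,100\rho(z))$ we have
$|\rho-\rho(z)|\leq\rho(z)/10$. A volume comparison then shows that, for
separated $Z$, no point lies in more than $D=D(d)$ of these larger balls.
Define
\begin{equation}\label{eq:D}
 V=\sum_Q\min\{1,m_Q\},\qquad
 \D=V+\max_{Z\text{ separated}}\sum_{z\in Z}N(z).
\end{equation}

\begin{lemma}[Peaks]\label{lem:peaks}
There is a separated set $Z_*$ of cell centers such that
$m(z)=e^{\rho(z)^2}$ and $N(z)\geq c\{\rho(z)^2/\log\rho(z)\}^d$ for
$z\in Z_*$, and such that every separated $Z$ satisfies
\[
 \sum_{z\in Z}\rho(z)^a\leq C\sum_{z\in Z_*}\rho(z)^a,\qquad a\geq d.
\]
In particular, $\sum_{z\in Z}\rho(z)^{2d-1/5}\leq C\D$.
\end{lemma}

\begin{proof}
Call a cell center $q\in\Omega$ a peak if $m(q)=e^{\rho(q)^2}$.
Lemma~\ref{lem:size}(b), with $R=b/(4\sqrt d)$, bounds $N$ from below at
peaks. Given $z\in\Omega$, let $q$ be the center of a cell attaining the
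maximum in $\rho(z)$. Then
\[
 \rho(q)\leq\rho(z)+\eta|z-q|=\sqrt{\log m(q)}\leq\rho(q).
\]
So $q$ is a peak, $\rho(z)\leq\rho(q)$, and $z\in\B(q,\rho(q)/\eta)$.

Go through the peaks in decreasing order of $\rho$, and keep $q$ if
$\B(q,\rho(q)/\eta)$ misses the corresponding balls of the peaks already
kept. Let $Z_*$ be the resulting set. Each $z\in Z$ can be assigned to some
$q\in Z_*$ with $\rho(z)\leq\rho(q)$ and $|z-q|\leq3\rho(q)/\eta$. By
comparing volumes, the points assigned to $q$ satisfy
$\sum\rho(z)^d\leq C\rho(q)^d$. Multiply by $\rho(q)^{a-d}$ and sum over $q$.
\end{proof}

\section{Local approximation of Gaussian mixture densities}\label{sec:local}

Fix $G_0\in\U_B(G)$, and put $\nu_0=nG_0$ and $F_0=\phi*\nu_0$. For a finite
positive measure $\nu$ and $z\in\Omega$, let
\[
 F_\nu=\phi*\nu,\qquad y_\nu=\frac{F_\nu}{F_0}-1,\qquad
 \Psi^z(\nu)=\int\bigl(1_{\B(z,3r)}(x)+e^{-|x-z|^2/10}\bigr)\chi(y_\nu)F_0\,dx.
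\]

\begin{proposition}[Dimension of a local ball]\label{prop:local}
Let $z\in\Omega$, and let $A$ be a Borel subset of $\B(z,r)\cap\{F_0\geq1\}$.
As classes of functions on $A$,
\begin{enumerate}
\item[(a)] $\{y_\nu:\Psi^z(\nu)\leq e^{5r^2}\}$ is
$(r^{2d+1},r^{2d+1})$-approximable;
\item[(b)] $\{y_\nu:\Psi^z(\nu)\leq e^{r}\}$ is
$(C\{N(z)+r^{2d-1/5}\},r^{2d+1})$-approximable.
\end{enumerate}
\end{proposition}

Throughout the section we move the origin to $z$, and we write
$\mathcal K=\{\nu:\Psi^z(\nu)\leq e^r\}$.

\subsection{Reduction to a lattice}

Suppose $\Psi^z(\nu)\leq e^{5r^2}$. We have $F_\nu\leq(3+\chi(y_\nu))F_0$,
and \eqref{eq:envelope} gives $F_0(x)\leq Ce^{2r^2+|x|^2/20}$. Hence
\[
 \int e^{-|\theta|^2/12}\,d\nu=(6/5)^{d/2}\int e^{-|x|^2/10}F_\nu\,dx
 \leq Ce^{5r^2}.
\]
If $|x|\leq3r$ and $|\theta|>20r$, then $|x-\theta|^2/2\geq0.36|\theta|^2$.
It follows that
\begin{equation}\label{eq:far}
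 \nu(\B_{20r})\leq e^{40r^2},\qquad
 \sup_{|x|\leq3r}\int_{|\theta|>20r}\phi(x-\theta)\,d\nu\leq e^{-80r^2}.
\end{equation}

The next lemma is a sampling formula. Its kernel is built from a product of
sinc functions, as in \citet{Ingham1934}.

\begin{lemma}[Sampling]\label{lem:sampling}
There are a spacing $s\asymp1/(r\log r)$ and a continuous function $\kappa$
with $|\kappa(x)|\leq Ce^{-60r\min\{|x|,r\}}$ such that, with
$\Lambda=s\Z^d\cap\B_{2r}$,
\[
 \Bigl|F_\nu(x')-\sum_{x\in\Lambda}\kappa(x'-x)F_\nu(x)\Bigr|\leq e^{-9r^2}
 \quad\text{whenever }|x'|\leq r\text{ and }\Psi^z(\nu)\leq e^{5r^2}.
\]
\end{lemma}

\begin{proof}
Let $\sinc u=(\sin u)/u$ and $J=\lfloor\log_2r^2\rfloor$, and put
\[
 g(u)=\prod_{j=0}^J\sinc(eru/2^j)^{120\cdot2^j},\qquad T=120er(J+1).
\]
Then $g$ is the characteristic function of a law on $[-T,T]$. For
$|u|\geq1/r$, the factor with the largest $j\leq J$ such that $2^j\leq r|u|$
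gives $|g(u)|\leq e^{-60r\min\{|u|,r\}}$. Set
\[
 s=\frac{\pi}{3T},\qquad \kappa_1(u)=s\,\frac{\sin(2Tu)}{\pi u}\,g(u),
 \qquad\kappa(x)=\prod_{l=1}^d\kappa_1(x_l).
\]
The bound on $\kappa$ follows from $|\kappa_1|\leq|g|$.

The Fourier transform of $\kappa_1/s$ takes values in $[0,1]$, equals one on
$[-T,T]$, and vanishes outside $(-3T,3T)$. Since $2\pi/s=6T$, Poisson
summation shows that $\sum_{x\in s\Z^d}\kappa(x'-x)e^{i\xi\cdot x}$ has
modulus at most one for all $\xi$, and equals $e^{i\xi\cdot x'}$ for
$\xi\in[-T,T]^d$. By Fourier inversion,
\[
 \Bigl|\phi(x'-\theta)-\sum_{x\in s\Z^d}\kappa(x'-x)\phi(x-\theta)\Bigr|
 \leq Ce^{-T^2/2}.
\]
For $|x'|\leq r$, the terms with $x\notin\Lambda$ sum to at most
$Cs^{-d}e^{-60r^2}$ in modulus. After dropping them, the error is at most
$e^{-50r^2}$, uniformly in $\theta$. Integrate this over $\B_{20r}$ against
$\nu$, and use \eqref{eq:far} for this integral and for the rest of $\nu$.
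\end{proof}

Let $M=|\Lambda|\asymp(r/s)^d\asymp(r^2\log r)^d$. For $a\in\R^\Lambda$,
define a function and a seminorm by
\[
 u_a=\sum_{x\in\Lambda}a_xK(x,\cdot),\qquad
 [a]=\sup_{\nu\in\mathcal K}\int|u_a|\,d\nu.
\]
We will show that $[a]$ is small on a subspace of small codimension.

\subsection{Fourth powers}

Write $K(x,\theta)=\phi(\theta)e^{x\cdot\theta-\varphi(x)}$, where
$\varphi(x)=|x|^2/2+\log w(x)$. The function $\varphi$ is a maximum of convex
quadratics, so it is convex. It is $5r$-Lipschitz on $\B_{4r}$. If
$x_1,\ldots,x_4$ have mean $\bar x$, then
\begin{equation}\label{eq:product}
 \prod_{i=1}^4K(x_i,\cdot)^{1/4}
 =e^{\varphi(\bar x)-\frac14\sum_i\varphi(x_i)}K(\bar x,\cdot),
\end{equation}
and the exponential factor is at most one. Let $\Lambda_0=4s\Z^d\cap\B_{2r}$,
and for $v\in\R^{\Lambda_0}$ put
\[
 p_v=\sum_{x\in\Lambda_0}v_xK(x,\cdot)^{1/4}.
\]
Expanding by \eqref{eq:product} gives $p_v^4=u_{a(v)}$ with
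$a(v)\in\R^\Lambda$. For $|v|,|v'|\leq1$,
\begin{equation}\label{eq:coef}
 \norm{a(v)}_1\leq M^2,\qquad\norm{a(v)-a(v')}_1\leq4M^2|v-v'|.
\end{equation}

We need a form of the classical two-constants estimate.

\begin{lemma}[Propagation of smallness]\label{lem:two}
There is $B_1=B_1(d,b,B)\geq1$ with the following property. Let $p$ be entire
on $\C^d$. If $|p|\leq A_0$ on a cell $Q$, and $|p|\leq A_1$ on the complex
ball of radius $B_1$ about $c_Q$, then $|p|\leq5\sqrt{A_0A_1}$ on
$\B(c_Q,B+1)$.
\end{lemma}

\begin{proof}
We may assume $0<A_0<A_1=1$. Restrict $p$ to a line through $c_Q$,
parametrized so that $0$ corresponds to $c_Q$ and the unit length is
$b/(4\sqrt d)$. Then $[-1,1]$ lies in $Q$, and for a constant $\lambda\geq2$
the target points lie in $[-\lambda/2,\lambda/2]$. Choose $B_1$ so that
$|p|\leq1$ on the complex disc of radius $\lambda^3/2$. Choose $k\geq0$ with
$\lambda^{-2k-2}<A_0\leq\lambda^{-2k}$. On $[-\lambda/2,\lambda/2]$, the
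Taylor polynomial of degree $k$ is within $2A_0$ of $p$. It is thus bounded
by $3A_0$ on $[-1,1]$. By the extremal property of Chebyshev polynomials, it
is bounded by $3A_0\lambda^k$ on $[-\lambda/2,\lambda/2]$. There
$|p|\leq5A_0\lambda^k\leq5\sqrt{A_0}$.
\end{proof}

\begin{lemma}[Control of fourth powers]\label{lem:fourth}
There is a subspace $U\subseteq\R^{\Lambda_0}$ with $\codim U\leq N(z)$ such
that $[a(v)]\leq e^{3t}$ for all $v\in U$ with $|v|\leq1$.
\end{lemma}

\begin{proof}
Let $\bar K(\theta)=\max_{x\in\Lambda_0}K(x,\theta)$, and consider the bounded
family of vectors
\[
 \xi(\theta)=m(\theta)^{1/2}\bar K(\theta)^{1/4}
 \bigl(K(x,\theta)^{1/4}\bigr)_{x\in\Lambda_0},\qquad\theta\in\B_{21r}.
\]
To a finite set $\Theta$, attach the $|\Theta|$-dimensional volume of the
parallelepiped spanned by $e^{-t}\xi(\theta)$, $\theta\in\Theta$. The empty
set has volume one. These volumes are bounded, so we can choose $\Theta$ with
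at least half the supremal volume. By deleting or adding a point, we see that
\begin{enumerate}
\item[(1)] for $\theta\in\Theta$, the vector $\xi(\theta)$ is at distance at
least $e^t/2$ from the span of $\xi(\Theta\setminus\{\theta\})$;
\item[(2)] for $\theta\in\B_{21r}$, it is at distance at most $2e^t$ from the
span of $\xi(\Theta)$.
\end{enumerate}

Fix $\theta\in\Theta$. By (1), some unit vector $v$ is orthogonal to
$\xi(\Theta\setminus\{\theta\})$ and has
$\langle v,\xi(\theta)\rangle\geq e^t/2$. Let $x$ attain $\bar K(\theta)$. By
\eqref{eq:product}, $u=M^{-1}p_v^2K(x,\cdot)^{1/2}$ is a test function. It
vanishes on $\Theta\setminus\{\theta\}$, since $m>0$ on $\Theta$. Also
$m(\theta)u(\theta)=\langle v,\xi(\theta)\rangle^2/M\geq e^t$. So $\Theta$ is
resolved, and $U=\xi(\Theta)^\perp$ has codimension at most $N(z)$.

Now let $v\in U$ with $|v|\leq1$, and let $Q\subset\B_{21r}$ be a cell with
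$m_Q>0$. For $x\in\Lambda_0$, the function $K(x,\cdot)^{1/4}$ is entire, and
its modulus varies by a factor at most $e^{Cr}$ on the complex ball of radius
$B_1$ about $c_Q$. By this and (2), Lemma~\ref{lem:two} applies to $p_v$ with
\[
 A_0=e^{t+Cr}m_Q^{-1/2}\bar K(c_Q)^{-1/4},\qquad A_1=e^{Cr}\bar K(c_Q)^{1/4}.
\]
Hence $p_v^4\leq e^{2t+Cr}/m_Q$ on $\B(c_Q,B+1)$. Coupling $G_0$ with $G$ and
summing over $O(r^d)$ cells gives
\[
 \int_{\B_{20r}}p_v^4\,\omega\,d\nu_0\leq e^{2t+Cr}.
\]
The function $p_v^4/M^2$ is a test function. Lemma~\ref{lem:test} and
\eqref{eq:far} therefore bound the same integral over the complement of
$\B_{20r}$ by one.

Finally, let $\nu\in\mathcal K$. The inequality
$|y|\leq\sqrt{8\chi(y)}+2\chi(y)$ and Lemma~\ref{lem:weight} give
\[
 |F_\nu-F_0|/w\leq e^{Cr}\{1+\chi(y_\nu)F_0\}\quad\text{on }\B_{3r}.
\]
So $|\int p_v^4\,\omega\,d(\nu-\nu_0)|\leq e^{Cr}$ by Lemma~\ref{lem:test}.
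Since $p_v^4\geq0$ and $\omega\geq c$, we conclude that
$\int|u_{a(v)}|\,d\nu\leq e^{2t+Cr}\leq e^{3t}$.
\end{proof}

\subsection{From fourth powers to a subspace}

Two things remain: to pass from fourth powers to a linear space, and to
replace the large bound $e^{3t}$ by a small one. A determinant estimate does
the first, and a smoothing operator of low approximate rank does the second.

\begin{lemma}[A subspace of small integrals]\label{lem:subspace}
There is a subspace $W\subseteq\R^\Lambda$ with
$\codim W\leq C\{N(z)+r^{2d-1/5}\}$ on which $[a]\leq e^{-t}|a|$.
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing.} Put $\delta=r^{-2/5}$. Let $\prox(y)$ be the
minimizer, and $\varphi_\delta(y)$ the minimum value, of
$x\mapsto\varphi(x)+|x-y|^2/(2\delta)$. The map $\prox$ is $1$-Lipschitz, and
$\prox(x+\delta g)=x$ for each subgradient $g$ of $\varphi$ at $x$
\citep{Moreau1965}. It follows that $|\prox(y)-y|\leq5\delta r$ on $\B_{3r}$.
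By strong convexity,
\begin{equation}\label{eq:E}
 E(y,x):=\exp\Bigl\{\varphi_\delta(y)-\varphi(x)-\frac{|x-y|^2}{2\delta}\Bigr\}
 \leq\exp\Bigl\{-\frac{|x-\prox(y)|^2}{2\delta}\Bigr\}.
\end{equation}
Let $\Lambda^\pm=s\Z^d\cap\B_{2r\pm6\delta r}$ and
$\Sigma=s\Z^d\cap\B_{6\delta r}$. Then
$|\Lambda^+\setminus\Lambda^-|\leq C\delta M$. For $h\in\Sigma$, define
$E_h:\R^\Lambda\to\R^{\Lambda^+}$ on coordinate vectors by
$E_he_x=E(x+h,x)e_{x+h}$, and put $\mathsf E=\sum_{h\in\Sigma}E_h$. For
$a'\in\R^{\Lambda^+}$ set
\[
 u'_{a'}(\theta)=\frac{\phi(\theta)}{\vartheta(\theta)}
 \sum_{y\in\Lambda^+}a'_ye^{y\cdot\theta-\varphi_\delta(y)},\qquad
 \vartheta(\theta)=\sum_{h\in\Sigma}e^{h\cdot\theta-|h|^2/(2\delta)},
\]
and $[a']'=\sup_{\nu\in\mathcal K}\int|u'_{a'}|\,d\nu$. Since
$u'_{E_ha}=u_a\,e^{h\cdot\theta-|h|^2/(2\delta)}/\vartheta$, we have
\begin{equation}\label{eq:transfer}
 [E_ha]'\leq[a]=[\mathsf Ea]'.
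\end{equation}

\emph{Step 2: a triangular basis close to $U$.} Let $\Pi$ be the orthogonal
projection onto $U^\perp$. The quadratic form $|v|^2+(e^{2t}-1)|\Pi v|^2$ has
determinant $e^{2t\codim U}$. Order $\R^d$ lexicographically, and apply the
Gram--Schmidt process for this form to $(e_x)_{x\in\Lambda_0}$. We obtain
orthonormal vectors $v^x$, supported on indices at most $x$, with entry
$e^{-\gamma_x}$ at $x$. Here $e^{\gamma_x}$ is the distance, in this form,
from $e_x$ to the span of its predecessors. Therefore
\begin{equation}\label{eq:GS}
 |v^x|\leq1,\qquad|\Pi v^x|\leq e^{-t},\qquad0\leq\gamma_x\leq t,\qquad
 \sum_x\gamma_x\leq tN(z).
\end{equation}
The order is compatible with addition. So $a(v^x)$ is also supported on
indices at most $x$, and its entry at $x$ is $e^{-4\gamma_x}$.

\emph{Step 3: assigning indices.} We choose $x(y)\in\Lambda_0$ for each
$y\in\Lambda^-$ so that
\begin{equation}\label{eq:assign}
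 |x(y)-\prox(y)|\leq Cs,\qquad
 \sum_{y\in\Lambda^-}\gamma_{x(y)}\leq Ct\{N(z)+\delta M\}.
\end{equation}
Let $\Gamma$ equal $\gamma_x$ on the half-open cube of side $4s$ centered at
$x\in\Lambda_0$. Let $O$ be the union of the half-open cubes of side $s$
centered at points of $\Lambda^-$. Then
$\B_{2r-7\delta r}\subseteq O\subseteq\B_{2r}$. The set $\prox(O)$ lies in
the domain of $\Gamma$ and contains $O'=\B_{2r-12\delta r}$. A $1$-Lipschitz
map does not increase volume, so the image under $\prox$ of Lebesgue measure
on $O$ dominates Lebesgue measure on $O'$. Thus
$\int_O(t-\Gamma\circ\prox)\geq\int_{O'}(t-\Gamma)$, which gives
\[
 \int_O\Gamma\circ\prox\leq(4s)^d\,tN(z)+Ct\delta r^d.
\]
In the cube about $y$, pick a point $y'$ minimizing $\Gamma\circ\prox$. Let
$x(y)$ be the center of the cube of side $4s$ containing $\prox(y')$. This
proves \eqref{eq:assign}.

It follows that $y-x(y)\in\Sigma$. Moreover $E(y,x(y))\geq c$. Indeed,
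$\log E(y,\cdot)$ vanishes at $\prox(y)$, is $Cr$-Lipschitz within distance
$Cs$ of that point, and $rs\leq1$.

\emph{Step 4: the determinant.} Let $\mathsf A$ be the
$\Lambda^+\times\Lambda^-$ matrix whose column $y$ is
$E_{y-x(y)}a(v^{x(y)})$. Its square submatrix with rows in $\Lambda^-$ is
triangular, with diagonal entries $E(y,x(y))e^{-4\gamma_{x(y)}}$. By
\eqref{eq:coef}, the singular values of this submatrix are at most $M^3$. If
$j$ of them are below $e^{-t/2}$, then its determinant and \eqref{eq:assign}
give
\[
 -Ct\{N(z)+\delta M\}-CM\leq-jt/2+3M\log M.
\]
Since $\log M\leq\delta t$, we get $j\leq C\{N(z)+\delta M\}$. Adding rows
does not decrease singular values. So $\mathsf A$ has at least
$|\Lambda^-|-j$ singular values that are at least $e^{-t/2}$.

Form $\mathsf A_0$ in the same way, with $v^x-\Pi v^x\in U$ in place of
$v^x$. By \eqref{eq:coef} and \eqref{eq:GS}, the operator norm of
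$\mathsf A-\mathsf A_0$ is at most $4M^3e^{-t}\leq e^{-t/2}/2$. Let $W'$ be
the span of the left singular vectors of $\mathsf A_0$ with singular value at
least $e^{-t/2}/2$. Its codimension in $\R^{\Lambda^+}$ is at most
$C\{N(z)+\delta M\}$. Each $a'\in W'$ equals $\mathsf A_0q$ for some $q$ with
$|q|\leq2e^{t/2}|a'|$. By Lemma~\ref{lem:fourth} and \eqref{eq:transfer},
every column of $\mathsf A_0$ has seminorm at most $e^{3t}$. Hence
\begin{equation}\label{eq:Wprime}
 [a']'\leq2\sqrt M\,e^{7t/2}|a'|\leq e^{4t}|a'|,\qquad a'\in W'.
\end{equation}

\emph{Step 5: the approximate rank of $\mathsf E$.} Put
$\ell=\sqrt{\delta t}=r^{2/5}$. Split $\Lambda^+$ into $O((r/\ell)^d)$ groups
of diameter at most $\ell$. Fix a group and a point $y_0$ in it, put
$x_0=\prox(y_0)$, and let $y$ range over the group. If $|x-x_0|>5\ell$, then
$0\leq\mathsf E_{yx}\leq e^{-8t}$ by \eqref{eq:E}. We replace these entries
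by zero.

If $|x-x_0|\leq5\ell$, then $|x-y|\leq6\ell+5\delta r\leq6\delta r$, so
$\mathsf E_{yx}=E(y,x)$. This is the product of a function of $y$, a function
of $x$, and $e^\zeta$, where
\[
 \zeta=(y-y_0)\cdot(x-x_0)/\delta,\qquad|\zeta|\leq5t.
\]
Replace $e^\zeta$ by its Taylor polynomial of degree $\lceil Ct\rceil$. For
large $C$ the relative error is at most $e^{-8t}$. The absolute error in the
entry is no larger, because $E\leq1$. The modified rows of the group have
rank $O(t^d)$. Altogether we obtain a matrix $\mathsf E_0$ with
\[
 \operatorname{rank}\mathsf E_0\leq C(rt/\ell)^d=Cr^{9d/5},\qquad
 \norm{\mathsf E-\mathsf E_0}_{\rm op}\leq CMe^{-8t}\leq e^{-5t}.
\]

Take $W=\{a:\mathsf E_0a=0,\ \mathsf Ea\in W'\}$. Its codimension is as
claimed, since $r^{9d/5}$ and $\delta M$ are both at most $r^{2d-1/5}$. For
$a\in W$, \eqref{eq:transfer} and \eqref{eq:Wprime} give
$[a]\leq e^{4t}|\mathsf Ea|\leq e^{-t}|a|$.
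\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
For $x\in\Lambda$, let $\psi_x=\kappa(\cdot-x)w(x)/F_0$ on $A$. By
Lemma~\ref{lem:weight} and the decay of $\kappa$, we have
$|\kappa(x'-x)|w(x)\leq Cw(x')$ for $x'\in A$. Since $F_0\geq1$ on $A$, it
follows that $|\psi_x|\leq e^{Cr}F_0^{-1/2}$. Put
$\mathsf f(\nu)=(F_\nu(x)/w(x))_{x\in\Lambda}$. If
$\Psi^z(\nu)\leq e^{5r^2}$, Lemma~\ref{lem:sampling} gives
\[
 y_\nu=-1+\sum_{x\in\Lambda}\mathsf f_x(\nu)\psi_x+y_3,\qquad
 |y_3|\leq e^{-9r^2}\quad\text{on }A.
\]
By \eqref{eq:envelope}, $\mu_A\leq e^{2r^2}$. As $M+1\leq r^{2d+1}$, this
proves (a) with $y_2=0$.

For $\nu\in\mathcal K$ and $a\in W$, we have
$|\langle a,\mathsf f(\nu)\rangle|=|\int u_a\,d\nu|\leq e^{-t}|a|$. So the
projection of $\mathsf f(\nu)$ on $W$ has length at most $e^{-t}$. Its
contribution to $y_\nu$ lies in the convex hull of the functions $\pm g_x$,
where $g_x=Me^{-t}\psi_x$. These satisfy $|g_x|\leq1/2$ and
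$\int_Ag_x^2F_0\leq1$. The constant $-1$ and the contribution of the
projection on $W^\perp$ lie in a fixed space of dimension at most
$1+\codim W$. This proves (b).
\end{proof}

\section{Likelihood risk and summation over blocks}\label{sec:risk}

\begin{theorem}[Risk and effective dimension]\label{thm:D}
With $\D$ as in \eqref{eq:D},
\[
 \sup_{G_0\in\U_B(G)}\Risk(G_0)\leq C\,\frac{\D}{n},\qquad
 \Mm(\U_b(G))\geq c\,\frac{\D}{n}.
\]
\end{theorem}

Theorem~\ref{thm:main} follows at once. The second inequality is proved in
Appendix~\ref{sec:lower}.

\begin{proof}[Proof of the upper bound]
Fix $G_0\in\U_B(G)$, and put $\nu=n\widehat G_n$ and $y=y_\nu$. The concave
function $l(a)=\sum_i\log(1+ay(X_i))$ attains its maximum over $[0,1]$ at
$a=1$. Also $\int yF_0=0$, and $2y/(2+y)\leq y-\chi(y)$ for $y\geq-1$. Hence
\begin{equation}\label{eq:basic}
 0\leq l'(1/2)=\sum_{i=1}^n\frac{2y(X_i)}{2+y(X_i)}\leq S_{\R^d}(y).
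\end{equation}
Since $(\sqrt{1+y}-1)^2\leq8\chi(y)\leq8|y|$,
\begin{equation}\label{eq:hell}
 nH^2(f_{\widehat G_n},f_{G_0})\leq8\Psi_{\R^d}(y)\leq16n.
\end{equation}

Let $Z$ be a maximal separated set. Partition $\Omega\cap\{F_0\geq1\}$ into
Borel sets $A_z\subseteq\B(z,\rho(z))$, $z\in Z$, and let $A_*$ be the rest of
$\R^d$. By \eqref{eq:envelope}, \eqref{eq:light} and Lemma~\ref{lem:peaks},
\[
 \mu_{A_*}\leq\operatorname{Vol}(\Omega)+\int_{\Omega^c}F_0
 \leq C\sum_{z\in Z}\rho(z)^d+CV\leq C\D.
\]
The balls $\B(z,3\rho(z))$ have bounded overlap, and the points of $Z$ are at
mutual distance at least one. So $\sum_z\Psi^z(\nu)\leq C_2\Psi_{\R^d}(y)$
for a constant $C_2$. Put $\epsilon=1/(64C_2)$.

Fix $z\in Z$. Let $Y_1$ and $Y_2$ be the variables that
Lemma~\ref{lem:approx} attaches to the classes in parts (b) and (a) of
Proposition~\ref{prop:local}, respectively, with $A=A_z$. Let
$Y_3=2n_{A_z}+2\mu_{A_z}$. Distinguish the cases $\Psi^z(\nu)\leq e^r$,
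$e^r<\Psi^z(\nu)\leq e^{5r^2}$ and $\Psi^z(\nu)>e^{5r^2}$, and use
\eqref{eq:trivial} in the last. This gives
\[
 S_{A_z}(y)+\frac{\Psi_{A_z}(y)}{32}-\epsilon\Psi^z(\nu)
 \leq Y^z:=Y_1+(Y_2-\epsilon e^r)_++(Y_3-\epsilon e^{5r^2})_+.
\]
We have $\E Y_2^2\leq Cr^{4d+2}$, $\E Y_3^2\leq Ce^{4r^2}$ and
$(Y-a)_+\leq Y^2/a$ for $a>0$. Therefore
$\E Y^z\leq C\{N(z)+\rho(z)^{2d-1/5}\}$.

Sum over $z$, apply \eqref{eq:trivial} on $A_*$, and use \eqref{eq:basic}. We
obtain
\[
 \frac{\Psi_{\R^d}(y)}{64}\leq2n_{A_*}+2\mu_{A_*}+\sum_{z\in Z}Y^z.
\]
By Lemma~\ref{lem:peaks}, the right side has expectation at most $C\D$. The
claim follows from \eqref{eq:hell}.
\end{proof}

The estimator entered only through \eqref{eq:basic}. The same bound therefore
holds for a maximizer over any convex class containing $G_0$. If the log
likelihood is maximized only to within $\gamma$, then $l'(1/2)\geq-2\gamma$,
and the bound increases by at most $C\gamma/n$.

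\begin{proof}[Proof of Corollary~\ref{cor:thick}]
For $G_0\in\mathcal G$, choose $G$ as in the definition of thickness. Then
$\Risk(G_0)\leq C\Mm(\U_b(G))\leq C\Mm(\mathcal G)$. For the two displayed
classes, let $G$ be the image of $G_0$ under
$\theta\mapsto(1-b/|\theta|)_+\theta$. Then $G_0\in\U_b(G)$. Each
$G'\in\U_b(G)$ can be coupled with $G_0$ so that
$|\theta'|\leq\max\{|\theta|,b\}$, and so it belongs to the class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $b=B=1$. Lemmas~\ref{lem:size}(a) and \ref{lem:peaks} give
$\D\leq V+C\sum_{z\in Z_*}\rho(z)^{2d}$. Since $nf_G\geq cm_Q$ on $Q$, we have
$V\leq C\int\min\{1,nf_G\}$. For $z\in Z_*$, the cell of $z$ has mass
$e^{\rho(z)^2}$, so $nf_G\geq e^{\rho(z)^2/2}$ on $\B(z,\rho(z)/4)$. These
balls are disjoint. Hence
$\sum_{z\in Z_*}\rho(z)^{2d}\leq C\int(\log_+nf_G)^{d/2}$.
\end{proof}

\appendix

\section{Matching lower bound at each mixing law}\label{sec:lower}

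We use a version of the lemma of \citet{Assouad1983} in which orthogonality
is needed only within each block.

\begin{lemma}[Blockwise hypercubes]\label{lem:assouad}
Let $\nu_*$ be a positive measure with $\nu_*(Q)=m_Q$ for all $Q$, and put
$F_*=\phi*\nu_*$. Let $\beta_{jk}$ be finitely many signed measures, each with
zero total mass on every cell, such that $\sum_{j,k}|\beta_{jk}|\leq\nu_*/2$.
Put $\Delta_{jk}=\phi*\beta_{jk}$, and assume
$\int\Delta_{jk}^2/F_*\leq1/16$. Let $I_j$ be Borel sets that cover each point
at most $D$ times. If, for each $j$, the functions $\Delta_{jk}$ are
orthogonal in $L^2(I_j,dx/F_*)$, then
\[
 n\,\Mm(\U_b(G))\geq\frac1{12D}\sum_{j,k}\int_{I_j}\frac{\Delta_{jk}^2}{F_*}.
\]
\end{lemma}

\begin{proof}
For signs $\varepsilon_{jk}$, the law
$(\nu_*+\sum\varepsilon_{jk}\beta_{jk})/n$ lies in $\U_b(G)$. Its mixture
density is $F_\varepsilon/n$, where
$F_\varepsilon=F_*+\sum\varepsilon_{jk}\Delta_{jk}\in[F_*/2,3F_*/2]$. Given an
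estimator $\widetilde f$, let $\widetilde F$ be $n\widetilde f$ truncated to
this interval. Let $a_{jk}$ be the norm of $\Delta_{jk}$ in
$L^2(I_j,dx/F_*)$, omitting indices for which it is zero. Let $T_{jk}$ be the
inner product of $\widetilde F-F_*$ with $\Delta_{jk}/a_{jk}$ in that space.
Bessel's inequality gives
\[
 nH^2(\widetilde f,F_\varepsilon/n)
 \geq\frac16\int\frac{(\widetilde F-F_\varepsilon)^2}{F_*}
 \geq\frac1{6D}\sum_{j,k}(T_{jk}-\varepsilon_{jk}a_{jk})^2.
\]
If two sign vectors differ only at $(j,k)$, the Kullback--Leibler divergence
between their sample laws is at most $8\int\Delta_{jk}^2/F_*\leq1/2$. Their
total variation distance is then at most $1/2$. So the two expectations of
$(T_{jk}-\varepsilon_{jk}a_{jk})^2$ sum to at least $a_{jk}^2$. Average over
the signs.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:D}]
Write $\mathfrak m=n\Mm(\U_b(G))$. Let $Z$ be separated. For each $z\in Z$
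with $N(z)>0$, choose a resolved set $\Theta_z$ of size $N(z)$, and put
\[
 \nu_z=\frac1{DN(z)}\sum_{\theta\in\Theta_z}m(\theta)\delta_\theta,\qquad
 I_z=\B(z,100\rho(z)).
\]
A cell meets at most $D$ of the sets $\Theta_z$, so $\sum_z\nu_z(Q)\leq m_Q$.
Obtain $\nu_*$ from $\sum_z\nu_z$ by placing the missing mass at the cell
centers. Let $\norm{\cdot}_z$ be the norm of $L^2(I_z,dx/F_*)$.

Let $\beta$ be a signed measure on $\Theta_z$. Apply Lemma~\ref{lem:test} to
the test function attached to $\theta\in\Theta_z$. Then use Cauchy--Schwarz
and the bound $F_*\leq e^{Cr}w^2$ on $\B(z,3r)$. This gives
\begin{equation}\label{eq:inverse}
 |\beta(\{\theta\})|\leq e^{Cr-t}\,m(\theta)\,\norm{\phi*\beta}_z.
\end{equation}
The measures on $\Theta_z$ with zero mass on every cell form a space of
dimension at least $N(z)-Cr^d$. By \eqref{eq:inverse}, $\norm{\phi*\beta}_z$
is a Euclidean norm on it. Choose an orthogonal basis $(\beta_{zk})_k$ with
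squared norms $1/32$. Since $N(z)\leq Cr^{2d}$, \eqref{eq:inverse} gives
$\sum_k|\beta_{zk}|\leq\nu_z/2$. In particular $|\Delta_{zk}|\leq F_*$, and
\[
 \int_{I_z^c}\frac{\Delta_{zk}^2}{F_*}\leq\int_{I_z^c}\phi*\nu_z
 \leq e^{2r^2}\int_{|x|>79r}\phi\leq\frac1{32}.
\]
Lemma~\ref{lem:assouad} now yields
\begin{equation}\label{eq:blocklower}
 \sum_{z\in Z}\{N(z)-C\rho(z)^d\}_+\leq C\mathfrak m.
\end{equation}
For $Z=Z_*$, each summand is at least $\rho(z)^d$ by Lemma~\ref{lem:peaks}.
The same lemma then gives $\sum_{z\in Z}\rho(z)^d\leq C\mathfrak m$ for every
separated $Z$. Returning to \eqref{eq:blocklower}, we get
$\sum_{z\in Z}N(z)\leq C\mathfrak m$.

It remains to bound $V$. Taking $Z$ maximal, we see that at most
$C\mathfrak m$ cells have their center in $\Omega$. Let $\mathcal L$ consist
of the other cells of positive mass. If $\sum_{Q\in\mathcal L}m_Q<V/2$, then
$V\leq C\mathfrak m$ and we are done. Assume the contrary.

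Fix a vector $h$ of length $b/(4\sqrt d)$, and now put
\[
 \nu_*=\sum_Q\frac{m_Q}2(\delta_{c_Q+h}+\delta_{c_Q-h}),\qquad
 \beta_Q=\epsilon m_Q(\delta_{c_Q+h}-\delta_{c_Q-h})\quad(Q\in\mathcal L).
\]
On $\mathcal L$ we have $m_Q\leq e^{r_0^2}$. For a small constant
$\epsilon\leq1/4$, it follows that
$\int\Delta_Q^2/F_*\leq4\epsilon^2m_Q\leq1/16$. Also
$\int_Q\Delta_Q^2\geq cm_Q^2$, and on $Q$,
\[
 F_*\leq C\bar m_Q,\qquad\text{where }
 \bar m_Q=\sum_{Q'}m_{Q'}e^{-|c_Q-c_{Q'}|^2/5}.
\]
By \eqref{eq:light}, $\sum_{Q\in\mathcal L}\bar m_Q\leq CV$. Apply
Lemma~\ref{lem:assouad} with $I_Q=Q$ to finite subsets of $\mathcal L$, and
pass to the limit. By Cauchy--Schwarz,
\[
 \mathfrak m\geq c\sum_{Q\in\mathcal L}\frac{m_Q^2}{\bar m_Q}
 \geq c\,\frac{(\sum_{Q\in\mathcal L}m_Q)^2}{\sum_{Q\in\mathcal L}\bar m_Q}
 \geq cV.\qedhere
\]
\end{proof}

\section{Rates for support, tail and moment classes}\label{sec:rates}

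We first record three estimates. For $L\geq1$ we have
$\Phi(u)\leq C(L^{d/2}+ue^{-L})$ and $\Phi(u)\leq Cu$. So
Theorem~\ref{thm:explicit} gives, for every $R>0$,
\begin{equation}\label{eq:U1}
 n\Risk(G)\leq C\bigl(R^dL^{d/2}+ne^{-L}+n\Pp_G\{|X_1|>R\}\bigr).
\end{equation}

Next let $L=\log(e+n)$, and suppose that $nG\{|\theta|>R\}<1$ with
$1\leq R=O(\sqrt L)$. Take $b=B=1$. Then $V\leq CR^d$, all cells with
$m_Q\geq1$ lie in $\B_{2R}$, and $\rho\leq\sqrt L$. Thus
$\Omega\subseteq\B_{C\sqrt L}$, and $\sum_{z\in Z}\rho(z)^d\leq CL^{d/2}$ for
separated $Z$. The function $u/\log(2+u/R)$ increases in $u$. Hence
Lemma~\ref{lem:size}(a) and Theorem~\ref{thm:D} give
\begin{equation}\label{eq:U2}
 n\Risk(G)\leq C\Bigl(\frac{L}{\log(2+\sqrt L/R)}\Bigr)^d.
\end{equation}

Finally, let $L$ exceed a large constant and let $R\geq b/(4\sqrt d)$. Suppose
that $m\leq e^L$ everywhere and $m\geq e^{0.8L}$ on $[-2R,2R]^d$. Then
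$0.8\sqrt L\leq\rho\leq\sqrt L$ on $[-R,R]^d$. The set
$\sqrt L\,\Z^d\cap[-R,R]^d$ is separated and has at least
$\max\{1,R/\sqrt L\}^d$ points. Applying Lemma~\ref{lem:size}(b) at each of
them gives
\begin{equation}\label{eq:L}
 n\Mm(\U_b(G))\geq c\Bigl(\frac{L}{\log(1+\sqrt L/R)}\Bigr)^d.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
(i) Here $L=\log(e+n/R^d)$, and $H^2\leq2$ accounts for the minimum with one.
If $R\leq\sqrt L$, then $\log(e+n)\asymp L$, and \eqref{eq:U2} applies with
radius $\sqrt d\,R$. If $R>\sqrt L$, use \eqref{eq:U1} with radius $CR$. Its
last two terms are at most $ne^{-L}\leq R^d$, so the bound is
$CR^dL^{d/2}$, as required.

For the lower bound, let $G$ be uniform on $[-R/2,R/2]^d$ and let $b=1/4$.
Then $\U_b(G)\subseteq\mathcal G$. The cells meeting $[-R/4,R/4]^d$ all have
the largest mass, which is a constant multiple of $n/R^d$. If $n/R^d$ exceeds
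a large constant, apply \eqref{eq:L} with $R/8$ in place of $R$. Otherwise
$V\geq cn$, and Theorem~\ref{thm:D} gives a constant lower bound.

(ii) Let $L=\log n$. For the upper bound take radius $CL^{1/\alpha}$, in
\eqref{eq:U1} if $\alpha\leq2$ and in \eqref{eq:U2} if $\alpha>2$. For the
lower bound, put $R=c_0L^{1/\alpha}$ and
\[
 G=(1-n^{-1/10})\delta_0+n^{-1/10}\operatorname{Unif}([-3R,3R]^d).
\]
If $b$ and $c_0$ are small constants and $n$ is large, then
$\U_b(G)\subseteq\mathcal G$ and \eqref{eq:L} applies. Its right side has the
claimed order for every $\alpha>0$.

(iii) Put $R=n^{1/(p+d)}$ and $q=d/\{2(p+d)\}$. Uniformly over $\mathcal G$
we have $\Pp_G\{|X_1|>u\}\leq Cu^{-p}$. Since $\Phi(u)\leq Cu^q$, H\"older's
inequality gives
\[
 \int_{2^j<|x|\leq2^{j+1}}\Phi(nf_G)
 \leq C(n2^{-jp})^q\,2^{jd(1-q)}=CR^{d/2}2^{jd/2}.
\]
The unit ball and the shells with $1\leq2^j\leq R$ thus contribute $O(R^d)$.
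The region $|x|>R$ contributes at most $CnR^{-p}=CR^d$. By
Theorem~\ref{thm:explicit}, the risk is at most $CR^d/n=Cn^{-p/(p+d)}$.

For the lower bound, let
$G=(1-c_0R^{-p})\delta_0+c_0R^{-p}\operatorname{Unif}([-R,R]^d)$. For small
constants $b$ and $c_0$ we have $\U_b(G)\subseteq\mathcal G$. At least $cR^d$
cells have mass at least $c$. So $V\geq cR^d$, and Theorem~\ref{thm:D}
completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Assouad(1983)]{Assouad1983}
Assouad, P. (1983). Deux remarques sur l'estimation.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{296} 1021--1024.

\bibitem[Blum and Kalai(1999)]{BK1999}
Blum, A. and Kalai, A. (1999). Universal portfolios with and without
transaction costs. \emph{Machine Learning} \textbf{35} 193--205.

\bibitem[Chen and Wu(2026)]{CW2026}
Chen, J. and Wu, Y. (2026). Sharp regret--Hellinger bounds for Gaussian
empirical Bayes via polynomial approximation. arXiv:2605.02070.

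\bibitem[Han et al.(2026)]{HSW2026}
Han, Y., Shen, Y. and Wu, Y. (2026). Self-regularization and structural
adaptation of NPMLE for Gaussian mixture models in all dimensions.
arXiv:2610.40566.

\bibitem[Hundrieser and Manole(2026)]{HM2026}
Hundrieser, S. and Manole, T. (2026). Minimax optimality of the NPMLE for
Gaussian mixtures in Hellinger distance. arXiv:2610.30109.

\bibitem[Ingham(1934)]{Ingham1934}
Ingham, A. E. (1934). A note on Fourier transforms.
\emph{J. London Math. Soc.} \textbf{9} 29--32.

\bibitem[Jiang(2026)]{Jiang2026}
Jiang, H. (2026). Polylogarithmic sparsity of randomly reweighted NPMLEs for
Gaussian mixtures. arXiv:2610.01088.

\bibitem[Kim and Guntuboyina(2022)]{KG2022}
Kim, A. K. H. and Guntuboyina, A. (2022). Minimax bounds for estimating
multivariate Gaussian location mixtures. \emph{Electron. J. Stat.}
\textbf{16} 1461--1484.

\bibitem[Moreau(1965)]{Moreau1965}
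Moreau, J.-J. (1965). Proximit\'e et dualit\'e dans un espace hilbertien.
\emph{Bull. Soc. Math. France} \textbf{93} 273--299.

\bibitem[Polyanskiy and Wu(2021)]{PW2021}
Polyanskiy, Y. and Wu, Y. (2021). Sharp regret bounds for empirical Bayes and
compound decision problems. arXiv:2109.03943.

\bibitem[Puchkin and Zhivotovskiy(2023)]{PZ2023}
Puchkin, N. and Zhivotovskiy, N. (2023). Exploring local norms in exp-concave
statistical learning. arXiv:2302.10726.

\bibitem[Saha and Guntuboyina(2020)]{SG2020}
Saha, S. and Guntuboyina, A. (2020). On the nonparametric maximum likelihood
estimator for Gaussian location mixture densities with application to
Gaussian denoising. \emph{Ann. Statist.} \textbf{48} 738--762.

\bibitem[van de Geer(1996)]{vdG1996}
van de Geer, S. (1996). Rates of convergence for the maximum likelihood
estimator in mixture models. \emph{J. Nonparametr. Stat.} \textbf{6} 293--310.

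\bibitem[Wang and Li(2026)]{WL2026}
Wang, X. and Li, Z. (2026). Sharp Hellinger risk of the multivariate Gaussian
NPMLE. arXiv:2611.31728.

\bibitem[Witt Nystr\"om(2014)]{WN2014}
Witt Nystr\"om, D. (2014). Transforming metrics on a line bundle to the
Okounkov body. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{47} 1111--1161.

\bibitem[Zakharyuta(1975)]{Zakh1975}
Zakharyuta, V. P. (1975). Transfinite diameter, Chebyshev constants, and
capacity for compacta in $\C^n$. \emph{Math. USSR-Sb.} \textbf{25} 350--364.

\bibitem[Zhang(2009)]{Zhang2009}
Zhang, C.-H. (2009). Generalized maximum likelihood estimation of normal
mixture densities. \emph{Statist. Sinica} \textbf{19} 1297--1318.

\bibitem[Zhang and Volgushev(2026)]{ZV2026}
Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely
discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.

\end{thebibliography}
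\end{document}
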